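\documentclass[leqno,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newtheorem{nota}[theo]{Notation}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title[Degree growth of rational maps]
{Degree growth of rational maps and exterior powers of Jordan blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the largest possible subexponential factor in the degree growth of a dominant rational self-map $f$ of a projective variety of dimension $n$. In every codimension $p$ and every characteristic, $\deg_p(f^k)=O(k^{2p(n-p)}\lambda_p^k)$, where $\lambda_p$ is the dynamical degree. More precisely, we find the optimal exponent for each pattern of equalities among the ratios $\lambda_i/\lambda_{i-1}$. In particular, a birational map with $\lambda_1=1$ satisfies $\deg_1(f^k)=O(k^{2n-2})$, so degree sequences of intermediate growth do not exist. This answers a question of Urech. The proof rests on the Hodge index theorem, and the bounds are attained by exterior powers of a Jordan block. As a further application, a group of automorphisms of a compact K\"ahler $n$-fold that is unipotent on $H^{1,1}$ acts there with nilpotency class at most $n-1$, as conjectured by Dinh, Lin, Oguiso and Zhang.
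\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent Dynamical degrees entered complex dynamics through the work of Russakovskii and Shiffman \cite{RS97}, and the theory of discrete integrable systems through the algebraic entropy of Bellon and Viallet \cite{BV99}. They record the exponential rate at which the degrees of the iterates of a rational map increase. Their existence in general is due to Dinh and Sibony \cite{DS05}, Truong \cite{Tr20} and Dang \cite{Da20}. The factor that remains after the exponential has been divided out is much less understood. Pull-back by a rational map is not functorial on cohomology, and a degree sequence need not satisfy any linear recurrence; its growth rate can even be transcendental \cite{BDJ20}. So there is no matrix whose Jordan form would control this factor.

\begin{defi}\label{def:deg}
Let $X$ be an irreducible projective variety of dimension $n\ge1$ over an algebraically closed field, $H$ an ample divisor on $X$, and $f:X\dashrightarrow X$ a dominant rational map.
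\begin{itemize}
\item[(a)] For $0\le p\le n$, the \textbf{$p$-th degree} of $f^k$ is
$$\deg_p(f^k)=(\pi_2^*H)^p\cdot(\pi_1^*H)^{n-p},$$
where $\pi_1,\pi_2$ are the projections from the graph of $f^k$.
\item[(b)] The \textbf{dynamical degrees} are $\lambda_p=\lim_k\deg_p(f^k)^{1/k}$. The \textbf{multipliers} are $\mu_i=\lambda_i/\lambda_{i-1}$. They satisfy $\mu_1\ge\dots\ge\mu_n>0$.
\item[(c)] A \textbf{block} is a pair of integers $(a,b)$ with $0\le a<b\le n$ and
$$\mu_a>\mu_{a+1}=\dots=\mu_b>\mu_{b+1},\qquad(\mu_0:=\infty,\ \mu_{n+1}:=0).$$
\end{itemize}
We also allow $X$ to be a connected compact K\"ahler manifold, $H$ a K\"ahler class and $f$ a dominant meromorphic map. All results hold in both settings.
\end{defi}

\noindent The first part of the following question was asked by Urech \cite{Ur18}. The second part is its form for arbitrary maps and codimensions.\\

\noindent\textbf{Question}. Is there a birational map whose degrees grow faster than every polynomial but slower than every exponential? More generally, can $\deg_p(f^k)/\lambda_p^k$ grow faster than every polynomial?

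\begin{rema}
The closest earlier results known to us are the following. For birational maps of surfaces, subexponential growth is bounded, linear or quadratic, by work of Gizatullin, Cantat, and Diller and Favre (see \cite{DiF01}). If $\lambda_1^2>\lambda_2$, then $\deg_1(f^k)/\lambda_1^k$ converges. This is due to Boucksom, Favre and Jonsson \cite{BFJ08} for surfaces, and to Dang and Favre \cite{DF21} in any dimension in characteristic zero. Monomial maps were treated in \cite{FW12,Lin12}. For \emph{automorphisms} of zero entropy, polynomial growth is automatic and the problem is the exponent. Lo Bianco \cite{LB19} found it for threefolds, and Dinh, Lin, Oguiso and Zhang \cite{DLOZ22} proved $\deg_1(f^k)=O(k^{2n-2})$. Hu and Jiang \cite{HJ24} obtained the sharp bound $n^2$ for the polynomial volume growth of such automorphisms. For general rational maps, Cantat and Xie \cite{CX20} bounded unbounded degree sequences from below, and Xie \cite{Xie24} estimated mixed degrees up to subexponential factors. We are not aware of an earlier answer to the Question for general maps in dimension three or more.
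\end{rema}

\noindent We answer both parts negatively. Theorem \ref{main} states that if $(a,b)$ is a block and $a\le p\le b$, then
\begin{equation}\label{eq:main}
\boxed{\;C^{-1}\lambda_p^k\ \le\ \deg_p(f^k)\ \le\ C\,k^{2(p-a)(b-p)}\,\lambda_p^k\qquad(k\ge1)\;}
\end{equation}
for a constant $C$. The exponent is optimal for every pattern of blocks (Proposition \ref{sharp}), and it never exceeds $2p(n-p)$.\\

\noindent Our proof of optimality uses a computation from Reihani's study \cite{Re11} of Furstenberg transformations, the triangular skew products on a torus. There the $K$-theory of the torus is an exterior algebra, on which the transformation acts by the exterior powers of a triangular matrix. This matrix is compared with the full Jordan block of the Anzai transformation, and the exterior powers of that block are analyzed through their $\mathfrak{sl}(2,\mathbb C)$-weights. The highest weight on the $p$-th exterior power of a block of size $n$ is $p(n-p)$, which is the number in \eqref{eq:main}.

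A general rational map has no exterior algebra behind it. However, on a product of elliptic curves its mixed degrees would be sums of squared minors, and the Hodge index theorem supplies enough of the inequalities between minors to prove the upper bound. We find an almost invariant flag, obtain a triangular recursion dominated by a Jordan block, and add up the resulting weights over a subset of size $p$.

\begin{rema}
Several tools are borrowed. The axioms of Section \ref{sec:mixed} are those of the Lorentzian polynomials of Br\"and\'en and Huh \cite{BH20}. The inequalities in Appendix \ref{app:ineq} are known. The reverse Khovanskii--Teissier inequality is due to Xiao, Popovici, and Lehmann and Xiao (see \cite{LX17,Da20}, and \cite{HX24} for the Lorentzian version). The triangle inequality between mixed intersection numbers is a form of Ptolemy's inequality (see \cite{Huh25}). The weighted sums of Section \ref{sec:equal} are modelled on Lyapunov norms. Section \ref{sec:gap} is close in spirit to the avalanche principle \cite{GS01} and to the recursive inequalities of \cite{Xie24}, and we claim no priority for the case $p\in\{a,b\}$ of \eqref{eq:main}.
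\end{rema}

\noindent Section \ref{sec:mixed} isolates the properties of mixed degrees that we use. Section \ref{sec:anzai} computes the degrees of the Anzai matrix and proves optimality. Section \ref{sec:triangular} establishes the triangular recursion, and Section \ref{sec:equal} uses it to treat equal multipliers. Section \ref{sec:gap} separates the blocks, and Section \ref{sec:main} assembles the main theorem. Appendix \ref{app:ineq} proves the standard inequalities, and Appendix \ref{app:groups} contains the application to nilpotency classes.

\section{Mixed degrees of a rational map}\label{sec:mixed}

\noindent We write a symmetric $n$-linear form as a product $(v_1\cdots v_n)$. For positive sequences, $x_k\asymp y_k$ means that $x_k/y_k$ is bounded away from $0$ and $\infty$.

\begin{defi}
Let $V$ be a real vector space, and let $\cC\subset V$ be a nonempty set closed under sums and positive multiples. A symmetric $n$-linear form on $V$ is \textbf{Lorentzian} on $\cC$ if
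\begin{itemize}
\item[(L1)] it is positive on $\cC^n$;
\item[(L2)] for every product $M$ of $n-2$ elements of $\cC$ and all $v_1,\dots,v_r\in\cC$, the matrix $[(Mv_iv_j)]$ has at most one positive eigenvalue.
\end{itemize}
Condition (L2) is empty for $n=1$. For $v,w\in\cC$ we write $v\preceq w$ if $(vN)\le(wN)$ for every product $N$ of $n-1$ elements of $\cC$.
\end{defi}

\noindent Fixing some of the arguments in $\cC$ gives a Lorentzian form in the remaining ones, which we call a \emph{slice}. Condition (L2) passes to pointwise limits.

We use four inequalities, proved in Appendix \ref{app:ineq}. Let $M$ be as in (L2), put $q(x,y)=(Mxy)$, and let $u,v,w,z,A\in\cC$. Let $B$ and $E$ be products of $s$ and $n-s$ elements of $\cC$, respectively. Then
\begin{gather}
q(u,u)\,q(v,v)\le q(u,v)^2,\label{KT}\\
\left|\sqrt{q(u,w)q(v,z)}-\sqrt{q(u,z)q(v,w)}\right|\le\sqrt{q(u,v)q(w,z)},\label{Pt}\\
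(BE)(A^n)\le4^{s(n-s)}(BA^{n-s})(A^sE),\label{rKT}\\
v\preceq4^{n-1}\frac{(vA^{n-1})}{(A^n)}\,A.\label{dom}
\end{gather}

\begin{defi}\label{def:model}
Let $V=\bigoplus_{k\in\mathbb Z}\mathbb Re_k$, let $\cC$ be the set of nonzero vectors with nonnegative coordinates, and let $\sigma e_k=e_{k+1}$. A \textbf{model} of dimension $n$ is an $n$-linear form on $V$, Lorentzian on $\cC$, such that
$$(\sigma v_1\cdots\sigma v_n)=\delta\,(v_1\cdots v_n)$$
for a constant $\delta>0$. Its \textbf{degrees} are $d_p(k)=(e_k^pe_0^{n-p})$ for $k\ge0$.
\end{defi}

\begin{prop}\label{geom}
For $X,H,f$ as in Definition \ref{def:deg}, there is a model of dimension $n$ with $d_p(k)=\deg_p(f^k)$. Its constant $\delta$ is the degree of the generically finite map $f$.
\end{prop}
\begin{proof}
Let $\Gamma_L\subset X^{L+1}$ be the closure of the set of points $(x,f(x),\dots,f^L(x))$ with $x$ general. It is irreducible of dimension $n$. For $0\le k\le L$, let $H_k$ be the pull-back of $H$ from the factor with index $k$; it is nef. By the projection formula, $H_{k_1}\cdots H_{k_n}$ does not depend on $L$. The map $\Gamma_{L+1}\to\Gamma_L$ that forgets $x$ has degree $\delta$, so adding $1$ to every index multiplies this number by $\delta$. Hence
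$$(e_{k_1}\cdots e_{k_n}):=\delta^{-l}\,H_{k_1+l}\cdots H_{k_n+l}\qquad(l\text{ large})$$
is well defined and scales correctly under $\sigma$.

Since $H_k^n=\delta^kH^n>0$, the inequality $(D_1\cdots D_n)^n\ge\prod_iD_i^n$ for nef classes gives (L1). Condition (L2) is the Hodge index theorem for a product of $n-2$ nef classes. In the projective case it reduces, by continuity and Bertini's theorem, to the index theorem on a resolution of an irreducible surface; see \cite[Section 1.6]{La04}. In the K\"ahler case we apply the mixed Hodge--Riemann relations \cite{DN06} and continuity on a K\"ahler resolution of $\Gamma_L$.
\end{proof}

\noindent From now on the proof of \eqref{eq:main} uses only the model. We first recover the usual properties of dynamical degrees.

\begin{lemm}\label{basic}
In every model the following hold.
\begin{itemize}
\item[(i)] There is $\kappa\ge1$ such that $e_{k\pm1}\preceq\kappa e_k$ for all $k$.
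\item[(ii)] The limit $\lambda_p=\lim_kd_p(k)^{1/k}$ exists and is positive, and $d_p(k)/\lambda_p^k$ is bounded below by a positive constant.
\item[(iii)] We have $\lambda_0=1$ and $\lambda_n=\delta$, and $\mu_i=\lambda_i/\lambda_{i-1}$ is nonincreasing in $i$.
\end{itemize}
\end{lemm}
\begin{proof}
Part (i) holds for $k=0$ by \eqref{dom}, and $\sigma^{\pm1}$ preserves $\preceq$.

Apply \eqref{rKT} with $B=e_{k+l}^p$, $E=e_0^{n-p}$ and $A=e_k$. This gives $d_p(k+l)\le Cd_p(k)d_p(l)$ with $C=4^{p(n-p)}/(e_0^n)$. By Fekete's lemma, $\lambda_p$ exists and equals $\inf_{k\ge1}(Cd_p(k))^{1/k}$. By \eqref{KT}, $d_p(k)$ is log-concave in $p$. Since $d_0(k)=(e_0^n)$ and $d_n(k)=\delta^k(e_0^n)$, we get $\lambda_p\ge\delta^{p/n}$, and $\lambda_p$ is log-concave as well.
\end{proof}

\begin{nota}
We put $\Delta_p(k)=d_p(k)/\lambda_p^k$. Multipliers and blocks of a model are defined as in Definition \ref{def:deg}.
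\end{nota}

\begin{lemm}\label{ops}
Let a model of dimension $n$ be given.
\begin{itemize}
\item[(i)] \textnormal{(Rescaling)} For $\mu>0$, substituting $\mu^{-k}e_k$ for $e_k$ gives a model with multipliers $\mu_i/\mu$ and the same sequences $\Delta_p$.
\item[(ii)] \textnormal{(Duality)} Substituting $e_{-k}$ for $e_k$ gives a model with multipliers $\mu_n^{-1}\ge\dots\ge\mu_1^{-1}$, in which $\Delta_p$ is replaced by $\Delta_{n-p}$.
\end{itemize}
\end{lemm}
\begin{proof}
Both substitutions preserve $\cC$. The new constants are $\delta\mu^{-n}$ and $\delta^{-1}$. The new degrees are $\mu^{-pk}d_p(k)$ and $(e_{-k}^pe_0^{n-p})=\delta^{-k}d_{n-p}(k)$.
\end{proof}

\section{The Anzai matrix on a product of elliptic curves}\label{sec:anzai}

\noindent Let $\mathcal E$ be an elliptic curve, $X=\mathcal E^n$ and $H=\sum_i\mathrm{pr}_i^*(0)$. A nonsingular integer matrix $\mathsf A$ defines an isogeny $f$ of $X$. For integer linear forms $\ell_1,\dots,\ell_n:X\to\mathcal E$, the intersection number of the classes $\ell_i^*(0)$ is $\det(\ell_1,\dots,\ell_n)^2$. Expanding $(f^{k*}H)^p\cdot H^{n-p}$ therefore gives
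\begin{equation}\label{minors}
\deg_p(f^k)=p!\,(n-p)!\,\|\wedge^p\mathsf A^k\|^2,
\end{equation}
where $\|\cdot\|^2$ is the sum of the squares of the entries.

Let $\mathsf S_m$ be the unipotent Jordan block of size $m$, the matrix of the Anzai transformation. As shown in \cite[Section 6 and Appendix C]{Re11}, $\wedge^s\mathsf S_m-\mathsf I$ is similar over $\mathbb C$ to the lowering operator on the $s$-th exterior power of the irreducible $m$-dimensional representation of $\mathfrak{sl}(2,\mathbb C)$. The weights of this exterior power are
$$2(i_1+\dots+i_s)-s(m+1),\qquad1\le i_1<\dots<i_s\le m.$$
The largest is $s(m-s)$. So the largest Jordan block of $\wedge^s\mathsf S_m$ has size $s(m-s)+1$, and
\begin{equation}\label{weight}
\|\wedge^s\mathsf S_m^k\|\asymp k^{s(m-s)}\qquad(k\ge1).
\end{equation}

\begin{prop}\label{sharp}
For any integers $0=n_0<n_1<\dots<n_r=n$, there is an isogeny $f$ of $\mathcal E^n$ whose blocks are the pairs $(n_{i-1},n_i)$, and such that
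$$\deg_p(f^k)\asymp k^{2(p-a)(b-p)}\lambda_p^k$$
whenever $(a,b)$ is a block and $a\le p\le b$. For $r=1$ it can be taken to be an automorphism with $\lambda_1=1$.
\end{prop}
\begin{proof}
Put $m_i=n_i-n_{i-1}$, choose integers $c_1>\dots>c_r=1$, and let $\mathsf A=\bigoplus_ic_i\mathsf S_{m_i}$. Then
$$\wedge^p\mathsf A\cong\bigoplus_{s_1+\dots+s_r=p}\ \bigotimes_ic_i^{s_i}\wedge^{s_i}\mathsf S_{m_i}.$$
The scalar $\prod_ic_i^{s_i}$ is largest for exactly one summand, the one that fills the blocks in order. In it, every $s_i$ is $0$ or $m_i$, except possibly $s_i=p-a$ for the block $(a,b)$. By \eqref{minors} and \eqref{weight}, the multipliers are the numbers $c_i^2$ with multiplicities $m_i$, and the degrees grow as stated.
\end{proof}

\begin{example}
Table \ref{tab} lists the exponents of $k$ that this construction produces in dimension three. By Theorem \ref{main}, no map of a threefold exceeds them.
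\begin{table}[ht]
\caption{\it Optimal exponents for $n=3$}\label{tab}
\begin{tabular}{|c|c|c|}
\hline
multipliers & $p=1$ & $p=2$\\ \hline\hline
$\mu_1>\mu_2>\mu_3$ & 0 & 0\\ \hline
$\mu_1=\mu_2>\mu_3$ & 2 & 0\\ \hline
$\mu_1>\mu_2=\mu_3$ & 0 & 2\\ \hline
$\mu_1=\mu_2=\mu_3$ & 4 & 4\\ \hline
\end{tabular}
\end{table}
\end{example}

\section{A triangular recursion}\label{sec:triangular}

\noindent In this section, $V$ carries an arbitrary $n$-linear form that is Lorentzian on a cone $\cC$. Let $G$ be a group of linear automorphisms of $V$ preserving $\cC$ and the form. Let $S=S^{-1}$ be a finite generating set, with word length $|g|$. Fix $\omega\in\cC$ and $\kappa\ge1$ with
\begin{equation}\label{kappa}
s\omega\preceq\kappa\omega\qquad(s\in S).
\end{equation}
Such a $\kappa$ exists by \eqref{dom}. As $S$ is symmetric, we also have $\omega\preceq\kappa\,s\omega$.

\begin{nota}\label{rT}
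Given $\Theta\in\cC$ and $g\in G$, we put
\begin{align*}
T_j(g)&=\big((g\Theta)^j\,\omega^{n-j}\big)&&(0\le j\le n),\\
r_j(g)&=\big((g\Theta)^j\,(g\omega)\,\omega^{n-j-1}\big)\big/\,T_{j+1}(g)&&(0\le j\le n-1),
\end{align*}
and $T_j=T_j(1)$. Thus $r_j(1)=T_j/T_{j+1}$. By invariance of the form, $r_{n-1}(g)$ does not depend on $g$.
\end{nota}

\noindent The powers $\Theta,\Theta^2,\dots$ play the role of a flag. The next lemma says that the increments of the $j$-th coordinate are controlled by the $(j+1)$-st, as in a Furstenberg transformation.

\begin{lemm}\label{recursion}
For all $\Theta\in\cC$, $g\in G$, $s\in S$ and $0\le j\le n-2$,
$$\left|\sqrt{r_j(sg)}-\sqrt{r_j(g)}\right|\le n\kappa^{2n}\,\sqrt{r_{j+1}(g)}\ \frac{\sqrt{T_j(g)\,T_{j+2}(g)}}{T_{j+1}(g)}.$$
\end{lemm}
\begin{proof}
Put $u=g\omega$, $v=g\Theta$, $\eta=s^{-1}\omega$ and $l=n-j-1$. For $0\le i\le l$ let
$$y_i=\left(\frac{(v^j\,u\,\eta^i\omega^{l-i})}{(v^{j+1}\,\eta^i\omega^{l-i})}\right)^{1/2}.$$
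Then $y_0^2=r_j(g)$. Applying $s$ to all arguments shows that $y_l^2=r_j(sg)$.

For $0\le i<l$, let $q(x,x')=(v^j\eta^i\omega^{l-1-i}xx')$, so that
$$y_i^2=\frac{q(u,\omega)}{q(v,\omega)},\qquad y_{i+1}^2=\frac{q(u,\eta)}{q(v,\eta)}.$$
Dividing \eqref{Pt} by $\sqrt{q(v,\omega)q(v,\eta)}$ gives
$$|y_{i+1}-y_i|\le\left(\frac{q(u,v)\,q(\omega,\eta)}{q(v,\omega)\,q(v,\eta)}\right)^{1/2}.$$
Each of the four products on the right has at most $l$ factors $\eta$. By \eqref{kappa}, replacing these by $\omega$ changes the product by a factor between $\kappa^{-l}$ and $\kappa^l$. After the replacement, the numerator is $r_{j+1}(g)T_{j+2}(g)\cdot T_j(g)$ and the denominator is $T_{j+1}(g)^2$. Summing over $i$ proves the lemma.
\end{proof}

\noindent When $\Theta$ is almost invariant, the recursion is dominated by a Jordan block.

\begin{theo}\label{first}
Suppose that for every $\varepsilon>0$ there is $\Theta\in\cC$ with $s\Theta\preceq e^\varepsilon\Theta$ for all $s\in S$. Then there is a constant $C$, depending only on $n$ and $\kappa$, such that
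$$\big((g\omega)\,\omega^{n-1}\big)\le C\,(1+|g|)^{2(n-1)}\,(\omega^n)\qquad(g\in G).$$
\end{theo}
\begin{proof}
Write $g=s_k\cdots s_1$ with $k=|g|\ge1$, and put $g_i=s_i\cdots s_1$ and $g_0=1$. Choose $\Theta$ for $\varepsilon=1/k$. For $i\le k$ we have $g_i\Theta\preceq e\,\Theta$ and $\Theta\preceq e\,g_i\Theta$, hence
$$e^{-j}\le T_j(g_i)/T_j\le e^j.$$
Define
$$x_j(i)=\sqrt{r_j(g_i)\,T_{j+1}/T_j}\qquad(0\le j\le n-1).$$
Then $x_j(0)=1$ for all $j$, and $x_{n-1}(i)=1$ for all $i$. Multiplying the inequality of Lemma \ref{recursion} by $\sqrt{T_{j+1}/T_j}$, we obtain for $i<k$ and $j\le n-2$
$$\boxed{\,x_j(i+1)\le x_j(i)+c\,x_{j+1}(i),\,}\qquad c=n\kappa^{2n}e^{2n}.$$
In other words, $x(i+1)\le\big(\mathsf I+c(\mathsf S_n-\mathsf I)\big)x(i)$ in each coordinate. The matrix has nonnegative entries, so the inequality can be iterated:
$$x_0(k)\le\sum_{l=0}^{n-1}\binom klc^l\le n\,c^{n-1}k^{n-1}.$$
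Finally,
$$\big((g\omega)\,\omega^{n-1}\big)=r_0(g)\,T_1(g)=x_0(k)^2\,T_0\,\frac{T_1(g)}{T_1}\le e\,x_0(k)^2\,(\omega^n).$$
The class $\Theta$ depends on $k$, but it does not appear in the resulting bound.
\end{proof}

\section{Models with equal multipliers}\label{sec:equal}

\noindent Throughout this section we consider a model with $\mu_1=\dots=\mu_n=1$. Then $\delta=1$, so $\sigma$ preserves the form. The letter $C$ denotes positive constants that depend only on the model and may change from line to line.

We first allow infinite sums. The number $(e_ke_0^{n-1})$ equals $d_1(k)$ for $k\ge0$ and $d_{n-1}(-k)$ for $k<0$, so it grows subexponentially in $|k|$. By \eqref{dom}, for every $\varepsilon>0$ there is $C_\varepsilon$ with
$$(e_{k_1}\cdots e_{k_n})\le C_\varepsilon\,e^{\varepsilon(|k_1|+\dots+|k_n|)}.$$
Hence the form extends, by absolutely convergent series, to the vectors $\sum c_ke_k$ whose coefficients decay exponentially. It is Lorentzian on the nonzero vectors with nonnegative coefficients, as one sees by truncating and passing to the limit. In this section $V$ and $\cC$ denote the enlarged space and cone. Lemma \ref{basic}(i) remains true by multilinearity.

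The vector $\Theta_\varepsilon=\sum_ke^{-\varepsilon|k|}e_k$ satisfies $\sigma^{\pm t}\Theta_\varepsilon\preceq e^{t\varepsilon}\Theta_\varepsilon$. So Theorem \ref{first} applies to the group generated by $\sigma^t$, for every $t\ge1$.

\begin{nota}
Fix an integer $t\ge1$. Let $w_k=e^{-|k|/t}/Z$, where $Z=\sum_ke^{-|k|/t}$, so that $t\le Z\le3t$. Put
$$\Omega=\sum_kw_ke_k,\qquad\Omega_k=\sigma^k\Omega,\qquad T_j=(\Omega^je_0^{n-j}),\qquad\ell_j=T_j/T_{j-1}.$$
By \eqref{KT}, $\ell_1\ge\dots\ge\ell_n$. The constants $C$ do not depend on $t$.
\end{nota}

\noindent The numbers $\ell_j$ take the place of the weights of Section \ref{sec:anzai}. We will show that consecutive ones differ by a factor of at most $Ct^2$.

\begin{lemm}\label{phi}
There is $C_1\ge1$, depending only on $n$, such that $\phi(k)=C_1(1+|k|/t)^{2(n-1)}$ satisfies
$$\Omega_k\preceq\phi(k)\,\Omega,\qquad\Omega\preceq\phi(k)\,\Omega_k\qquad(k\in\mathbb Z).$$
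\end{lemm}
\begin{proof}
Comparing coefficients gives $\Omega_i\preceq e\,\Omega$ for $|i|\le t$. Apply Theorem \ref{first} with $S=\{\sigma^{\pm t}\}$, $\omega=\Omega$ and $\kappa=e$, and then apply \eqref{dom}. This gives $\Omega_{lt}\preceq C(1+|l|)^{2(n-1)}\Omega$, with $C$ depending only on $n$. Writing $k=lt+i$ with $|i|\le t$ and $|l|\le|k|/t$ proves the first relation. The second is obtained by applying $\sigma^k$ to the first relation for $-k$.
\end{proof}

\noindent Since $w_k\le e^{-|k|/t}/t$, for each fixed $N\ge0$ we have, uniformly in $t$,
\begin{equation}\label{moments}
\sum_kw_k\phi(k)^N=O(1),\qquad\sum_kw_k\,k^2\phi(k)^N=O(t^2).
\end{equation}

\begin{lemm}\label{bottom}
We have $C^{-1}\le\ell_n\le C$, and $e_k\preceq C\,\Omega_k$ for all $k$.
\end{lemm}
\begin{proof}
Expanding one factor gives
$$T_n=\sum_kw_k(e_k\Omega^{n-1})=\sum_kw_k(e_0\,\Omega_{-k}^{n-1}).$$
By Lemma \ref{phi}, it follows that
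$$\sum_kw_k\phi(k)^{1-n}\le\ell_n\le\sum_kw_k\phi(k)^{n-1}.$$
The right side is bounded by \eqref{moments}. The left side is at least the reciprocal of the right side, by the Cauchy--Schwarz inequality. Now \eqref{dom} gives $e_0\preceq4^{n-1}\ell_n^{-1}\Omega$, and we apply $\sigma^k$.
\end{proof}

\begin{prop}\label{nogap}
For $1\le i\le n-1$ we have $\ell_i\le C\,t^2\,\ell_{i+1}$.
\end{prop}
\begin{proof}
Put $j=i-1$. We use Notation \ref{rT} with $S=\{\sigma^{\pm1}\}$, $\omega=e_0$ and $\Theta=\Omega$. Here $\kappa$ comes from Lemma \ref{basic}(i) and does not depend on $t$. Lemma \ref{phi} gives
\begin{equation}\label{Tk}
\phi(k)^{-l}\,T_l\le T_l(\sigma^k)\le\phi(k)^l\,T_l\qquad(0\le l\le n),
\end{equation}
and the relation $e_k\preceq C\Omega_k$ gives $r_{j+1}(\sigma^k)\le C$. Since $T_jT_{j+2}/T_{j+1}^2=\ell_{i+1}/\ell_i$, Lemma \ref{recursion} yields
$$\left|\sqrt{r_j(\sigma^{k\pm1})}-\sqrt{r_j(\sigma^k)}\right|\le C\,\phi(k)^{2n}\sqrt{\ell_{i+1}/\ell_i}.$$
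We have $r_j(1)=1/\ell_i$, and $\phi$ increases with $|k|$. Summing from $0$ to $k$ and squaring, we get
\begin{equation}\label{rupper}
r_j(\sigma^k)\le\frac2{\ell_i}+C\,k^2\phi(k)^{4n}\,\frac{\ell_{i+1}}{\ell_i}.
\end{equation}

On the other hand, expand one factor $\Omega$ in $T_{j+1}$. By Lemma \ref{phi} and \eqref{Tk},
\begin{align*}
T_{j+1}=\sum_kw_k\,(\Omega^je_ke_0^{n-j-1})
&\le\sum_kw_k\,\phi(k)^j\,r_j(\sigma^k)\,T_{j+1}(\sigma^k)\\
&\le T_{j+1}\sum_kw_k\,\phi(k)^{2n}\,r_j(\sigma^k).
\end{align*}
Cancel $T_{j+1}$, insert \eqref{rupper} and use \eqref{moments}. The result is $\ell_i\le C(1+t^2\ell_{i+1})$. As $\ell_{i+1}\ge\ell_n\ge C^{-1}$, the term $1$ can be absorbed.
\end{proof}

\noindent It remains to compare the $p$ largest of the numbers $\ell_i$ with the $p$ smallest. This is the count that produced the highest weight in \eqref{weight}.

\begin{theo}\label{equal}
If all multipliers of a model of dimension $n$ equal $1$, then for $t\ge1$ and $0\le p\le n$,
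$$d_p(t)\le C\,t^{2p(n-p)},\qquad\big((e_0+\dots+e_{t-1})^n\big)\le C\,t^{n^2}.$$
\end{theo}
\begin{proof}
We have $(e_t^p\Omega^{n-p})=(e_0^p\Omega_{-t}^{n-p})\le e^nT_{n-p}$. So \eqref{rKT}, with $B=e_t^p$, $E=e_0^{n-p}$ and $A=\Omega$, gives
$$d_p(t)\le C\,\frac{T_{n-p}\,T_p}{T_n}=C\,(e_0^n)\prod_{i=1}^p\frac{\ell_i}{\ell_{n-p+i}}.$$
By Proposition \ref{nogap}, each of the $p$ quotients is at most $Ct^{2(n-p)}$. This proves the first bound.

Proposition \ref{nogap} and Lemma \ref{bottom} also give $\ell_i\le Ct^{2(n-i)}$, hence $T_n\le Ct^{n(n-1)}$. The second bound follows, because $e_0+\dots+e_{t-1}\preceq3e\,t\,\Omega$.
\end{proof}

\section{Splitting at a gap between multipliers}\label{sec:gap}

\noindent We return to an arbitrary model, with $V$ and $\cC$ as in Definition \ref{def:model}. Suppose that $\mu_a>\mu_{a+1}$ for some $1\le a\le n-1$, and fix $\rho$ with $\sqrt{\mu_{a+1}/\mu_a}<\rho<1$. Since $\lambda_{a-1}\lambda_{a+1}/\lambda_a^2=\mu_{a+1}/\mu_a$, we have
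\begin{equation}\label{small}
\frac{\sqrt{d_{a-1}(x)\,d_{a+1}(x)}}{d_a(x)}=O(\rho^x)\qquad(x\to\infty).
\end{equation}
For a matrix, one would now pass to the quotient by the $a$ most expanded directions. The next two results do this for a model.

\begin{lemm}\label{limit}
For every product $E=e_{k_1}\cdots e_{k_{n-a}}$, there is $c(E)>0$ such that
$$(e_x^aE)=c(E)\,\lambda_a^x\,\big(1+O(\rho^x)\big)\qquad(x\to\infty).$$
In particular, $d_a(x)\asymp\lambda_a^x$.
\end{lemm}
\begin{proof}
The implied constants may depend on $E$. For $0\le i\le a$ and $0\le l\le n-a$ put
$$h(i,l)=\big(e_{x+1}^i\,e_x^{a-i}\,e_{k_1}\cdots e_{k_l}\,e_0^{n-a-l}\big).$$
For $i,l\ge1$, let $M=e_{x+1}^{i-1}e_x^{a-i}e_{k_1}\cdots e_{k_{l-1}}e_0^{n-a-l}$. Then \eqref{Pt} reads
$$\left|\sqrt{h(i,l)h(i-1,l-1)}-\sqrt{h(i,l-1)h(i-1,l)}\right|\le\sqrt{(Me_{x+1}e_x)(Me_{k_l}e_0)}.$$
By Lemma \ref{basic}(i), uniformly in $x\ge0$,
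$$h(i,l)\asymp d_a(x),\qquad(Me_{x+1}e_x)\asymp d_{a+1}(x),\qquad(Me_{k_l}e_0)\asymp d_{a-1}(x).$$
Therefore \eqref{small} gives
$$\frac{h(i,l)\,h(i-1,l-1)}{h(i,l-1)\,h(i-1,l)}=1+O(\rho^x).$$
Multiply these relations over $1\le i\le a$ and $1\le l\le n-a$. Only the four corner terms survive. With $R_x(E)=(e_{x+1}^aE)/(e_x^aE)$, the result is
\begin{equation}\label{ratio}
R_x(E)=R_x(e_0^{n-a})\,\big(1+O(\rho^x)\big).
\end{equation}

Take first $E=e_{-1}^{n-a}$, for which $R_x(E)=R_{x+1}(e_0^{n-a})$. Then \eqref{ratio} shows that $\log R_x(e_0^{n-a})$ converges, with error $O(\rho^x)$. Since $R_x(e_0^{n-a})=d_a(x+1)/d_a(x)$, the limit is $\log\lambda_a$. For general $E$, \eqref{ratio} now gives $R_x(E)=\lambda_a(1+O(\rho^x))$. Taking the product over $x$ completes the proof.
\end{proof}

\begin{prop}\label{peel}
The formula
$$(v_1\cdots v_{n-a})'=\lim_{x\to\infty}\lambda_a^{-x}\,(e_x^a\,v_1\cdots v_{n-a})$$
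defines a model of dimension $n-a$ with multipliers $\mu_{a+1},\dots,\mu_n$. Its normalized degrees satisfy
$$\Delta'_s(k)\asymp\Delta_{a+s}(k)\qquad(0\le s\le n-a).$$
\end{prop}
\begin{proof}
The limit exists and satisfies (L1) by Lemma \ref{limit}. It satisfies (L2) because it is a limit of positive multiples of slices. The shift $\sigma$ multiplies it by $\delta/\lambda_a$. So it is a model.

Let $x\ge k\ge0$, and put $Y=e_0^{n-a-s}$. Apply \eqref{rKT} with $B=e_x^a$, $E=e_k^sY$ and $A=e_k$. After cancelling $\delta^k$, we get
$$(e_x^ae_k^sY)\,(e_0^n)\le4^{a(n-a)}\,d_a(x-k)\,d_{a+s}(k).$$
Next apply \eqref{rKT} to the slice by $Y$, which is a form in $a+s$ arguments, with $B=e_x^a$, $E=e_0^s$ and $A=e_k$. This gives
$$d_a(x)\,d_{a+s}(k)\le4^{as}\,(e_x^ae_k^sY)\,d_a(k).$$
Since $d_a(x)\asymp\lambda_a^x$, the two inequalities show that
$$(e_x^ae_k^sY)\asymp\lambda_a^{x-k}\,d_{a+s}(k),$$
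with constants independent of both $x$ and $k$. Letting $x\to\infty$, we obtain $d'_s(k)\asymp\lambda_a^{-k}d_{a+s}(k)$. Hence $\lambda'_s=\lambda_{a+s}/\lambda_a$, and both assertions follow.
\end{proof}

\section{The growth of the degrees}\label{sec:main}

\begin{theo}\label{main}
Let $f$ be a dominant rational self-map of an irreducible projective variety of dimension $n$ over an algebraically closed field, or a dominant meromorphic self-map of a connected compact K\"ahler manifold of dimension $n$. Let $(a,b)$ be a block and $a\le p\le b$. Then there is $C>0$ such that
$$C^{-1}\lambda_p^k\le\deg_p(f^k)\le C\,k^{2(p-a)(b-p)}\,\lambda_p^k\qquad(k\ge1).$$
For every pattern of blocks, the exponent $2(p-a)(b-p)$ is attained.
\end{theo}
\begin{proof}
Take the model of Proposition \ref{geom}. The lower bound is Lemma \ref{basic}(ii), and the last assertion is Proposition \ref{sharp}.

For the upper bound, put $m=b-a$ and $\mu=\mu_b$. Apply Proposition \ref{peel} at the index $a$, or do nothing if $a=0$. Then pass to the dual by Lemma \ref{ops}(ii). We obtain a model of dimension $n-a$ whose $s$-th normalized degree is $\asymp\Delta_{n-s}$. Its multipliers are $\mu_n^{-1},\dots,\mu_{b+1}^{-1}$, followed by $m$ copies of the strictly smaller number $\mu^{-1}$.

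Apply Proposition \ref{peel} to this model at the index $n-b$, or do nothing if $b=n$. Then rescale by Lemma \ref{ops}(i). The result is a model of dimension $m$ with all multipliers equal to $1$, whose $s$-th degree is $\asymp\Delta_{b-s}$. Theorem \ref{equal}, with $s=b-p$, gives
$$\Delta_p(k)\le C\,k^{2s(m-s)}=C\,k^{2(b-p)(p-a)}.\qedhere$$
\end{proof}

\begin{coro}
For every such $f$ and every $p$, we have $\deg_p(f^k)=O(k^{2p(n-p)}\lambda_p^k)$.
\end{coro}
\begin{proof}
Every $p$ satisfies $a\le p\le b$ for some block, and $(p-a)(b-p)\le p(n-p)$.
\end{proof}

\begin{coro}\label{zero}
The sequence $\deg_1(f^k)$ either grows exponentially or is $O(k^{2n-2})$. In the second case $f$ is birational (or bimeromorphic), and
$$\deg_p(f^k)=O(k^{2p(n-p)}),\qquad(H_0+\dots+H_{k-1})^n=O(k^{n^2}),$$
where the classes $H_i$ are those in the proof of Proposition \ref{geom}.
\end{coro}
\begin{proof}
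We have $\mu_1\cdots\mu_n=\delta\ge1$ and $\mu_i\le\mu_1=\lambda_1$, so $\lambda_1\ge1$. If $\lambda_1>1$, the growth is exponential. If $\lambda_1=1$, the same relations force $\delta=1$ and $\mu_i=1$ for all $i$, and Theorem \ref{equal} applies.
\end{proof}

\noindent Thus the bounds of \cite{DLOZ22,HJ24} for automorphisms hold for all birational maps with $\lambda_1=1$, with the same exponents.

\section{Concluding remarks}

\noindent{\bf I)} Theorem \ref{main} bounds $\deg_p(f^k)/\lambda_p^k$ but does not determine its order of growth for a given map. If $\mu_p>\mu_{p+1}$, Lemma \ref{limit} shows that this quotient converges exponentially fast to a positive limit. Inside a block, we do not prove that it is comparable to a power of $k$. Odd powers do occur: for the map $(x,y)\mapsto(x,xy)$ of the plane, the degrees grow linearly.\\

\noindent{\bf II)} The constant in Theorem \ref{first} depends only on $n$ and $\kappa$, and \eqref{dom} bounds $\kappa$ in terms of $\deg_1(f)/H^n$ and $\deg_{n-1}(f)/H^n$. So the bound for $\deg_1$ in Corollary \ref{zero} is uniform. For example, there is a constant $C(n,d)$ such that $\deg(f^k)\le C(n,d)\,k^{2n-2}$ for all $k\ge1$ and all birational maps $f$ of $\mathbb P^n$ with $\deg f=d$ and $\lambda_1=1$, over any algebraically closed field.

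\appendix

\section{Inequalities for Lorentzian forms}\label{app:ineq}

\noindent The following facts are known \cite{BH20,HX24,Huh25}. We prove them with the constants used above.

\begin{prop}
Every Lorentzian form satisfies \eqref{KT}--\eqref{dom}.
\end{prop}
\begin{proof}
The Gram matrix of $u,v$ for $q$ has positive trace and at most one positive eigenvalue. Its determinant is therefore at most $0$, which is \eqref{KT}.

For \eqref{Pt}, take the Gram matrix of $u,v,w,z$ and replace its diagonal by zeros. This subtracts a positive semidefinite matrix, so the new matrix $Q$ still has at most one positive eigenvalue. It has exactly one, since it is nonzero with trace $0$. Hence $\det Q\le0$. Put
$$\alpha=\sqrt{q(u,v)q(w,z)},\quad\beta=\sqrt{q(u,w)q(v,z)},\quad\gamma=\sqrt{q(u,z)q(v,w)}.$$
Expanding the determinant gives
$$-\det Q=(\alpha+\beta+\gamma)(-\alpha+\beta+\gamma)(\alpha-\beta+\gamma)(\alpha+\beta-\gamma).$$
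Any two of the last three factors have a positive sum. If one of them were negative, the other two would be positive, and $\det Q$ would be positive. So all three are nonnegative, and $|\beta-\gamma|\le\alpha$.

For \eqref{rKT}, write $B=u_1\cdots u_s$ and $E=v_1\cdots v_{n-s}$, and put
$$h(i,l)=(u_1\cdots u_i\,v_1\cdots v_l\,A^{n-i-l}).$$
For $i,l\ge1$, take $M=u_1\cdots u_{i-1}v_1\cdots v_{l-1}A^{n-i-l}$. The inequality $\alpha\le\beta+\gamma$ for the vectors $u_i,v_l,A,A$ becomes
$$h(i,l)\,h(i-1,l-1)\le4\,h(i,l-1)\,h(i-1,l).$$
Multiplying over $1\le i\le s$ and $1\le l\le n-s$ and cancelling, we get
$$h(s,n-s)\,h(0,0)\le4^{s(n-s)}\,h(s,0)\,h(0,n-s).$$
This is \eqref{rKT}. Its case $s=1$ is \eqref{dom}.
\end{proof}

\section{Applications to groups of automorphisms}\label{app:groups}

\noindent A group of zero entropy automorphisms of a compact K\"ahler $n$-fold has a subgroup of finite index that acts unipotently on cohomology. Dinh, Lin, Oguiso and Zhang \cite{DLOZ22} proved that the derived length of this action is at most $n-1$, and conjectured that its nilpotency class is at most $n-1$ as well. Theorem \ref{first} gives this bound. We do not treat the refinement that involves the Kodaira dimension.

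\begin{theo}
Let $X$ be a connected compact K\"ahler manifold of dimension $n\ge1$. Let $G$ be the image in $\mathrm{GL}(H^{1,1}(X,\mathbb R))$ of a group of automorphisms of $X$. If every element of $G$ is unipotent, then $G$ has nilpotency class at most $n-1$.
\end{theo}
\begin{proof}
By Kolchin's theorem, $G$ is triangular in some basis, hence nilpotent. Let $c$ be its class. We may assume that $c\ge1$, and that $G$ is generated by elements $g_1,\dots,g_c$ with
$$z=[g_1,[g_2,\dots,g_c]]\ne1.$$
Let $S=\{g_i^{\pm1}\}$. Let $\cC$ be the K\"ahler cone, on which the intersection form is Lorentzian, and fix $\omega\in\cC$.

The norm of $g\in G$ is bounded by a polynomial in $|g|$, because the generators are unitriangular. A finitely generated nilpotent group has polynomial growth. Hence $\Theta=\sum_{g\in G}e^{-\varepsilon|g|}g\omega$ converges to a K\"ahler class for every $\varepsilon>0$, and $s\Theta\preceq e^\varepsilon\Theta$ for $s\in S$. Theorem \ref{first} gives
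\begin{equation}\label{group}
\big((g\omega)\,\omega^{n-1}\big)\le C\,(1+|g|)^{2(n-1)}\qquad(g\in G).
\end{equation}

Since $z$ is unipotent, $P(l)=((z^l\omega)\,\omega^{n-1})$ is a polynomial in $l$, and it is positive on $\mathbb Z$. Suppose that $P$ is constant. The functional $\alpha\mapsto(\alpha\,\omega^{n-1})$ is positive on nonzero nef classes, so the orbit $\{z^l\omega\}$ is bounded. For each K\"ahler class $\alpha$, there is $N$ such that $N\omega-\alpha$ is K\"ahler, so $\{z^l\alpha\}$ is bounded too. The K\"ahler classes span $H^{1,1}(X,\mathbb R)$, so the unipotent map $z$ has bounded powers. Thus $z=1$, a contradiction. Hence $P$ is nonconstant and of even degree, and $\deg P\ge2$.

In a group of class $c$, the $c$-fold commutator is multiplicative in each variable. So $z^{k^c}=[g_1^k,[g_2^k,\dots,g_c^k]]$, and this element has word length $O(k)$. By \eqref{group}, $P(k^c)=O(k^{2(n-1)})$. Therefore $2c\le2(n-1)$.
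\end{proof}

\noindent The bound is attained by the group of unitriangular integer matrices acting on $\mathcal E^n$, as observed in \cite{DLOZ22}.

\end{document}
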